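\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Pr}{\mathbb{P}}
\renewcommand{\emptyset}{\varnothing}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\Ex}{\mathbb{E}}

\title{The size of epsilon-nets in an arbitrary range space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We give a variational formula for the worst-case size of $\eps$-nets in every range space of bounded VC-dimension.
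  It is accurate up to constant factors and involves only intersections of pairs of ranges.
  We also show that a single rounding algorithm solves every weighted hitting set instance to within a constant multiple of its hereditary integrality gap.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let $\cH$ be a hypergraph, or \emph{range space}, on a possibly infinite set $X$, with at least one nonempty edge.
Its \emph{trace} on a finite nonempty set $P \subseteq X$ is $\cH(P) \coloneqq \{A \cap P : A \in \cH\}$, and its \emph{VC-dimension} is the supremum of $|P|$ over all $P$ with $|\cH(P)| = 2^{|P|}$.
An \emph{$\eps$-net} for $\cH(P)$ is a subset of $P$ that meets all members of $\cH(P)$ with at least $\eps|P|$ elements.
For $\eps \in (0,1]$, let $f(\eps)$ be the least number such that every trace has an $\eps$-net of at most that size.
We measure the excess of $f(\eps)$ over $1/\eps$ by\footnote{If a disjoint union of copies of a trace is always contained in a trace, as happens for lines and for rectangles, then $f(\eta/j) \ge j f(\eta)$ for all positive integers $j$. In this case, $\rho(\eps)/(2\eps) \le f(\eps) \le \rho(\eps)/\eps$.}
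\[
  \rho(\eps) \coloneqq \sup_{\eps \le \eta \le 1} \eta \cdot f(\eta).
\]
Haussler and Welzl~\cite{HW} proved that $\rho(\eps) = O(\log(1/\eps))$ whenever the VC-dimension is bounded, and this cannot be improved in general~\cite{KPW}.
Since the work of Matou\v{s}ek, Seidel, and Welzl~\cite{MSW}, the central problem of the area has been to find the true order of $\rho$ for a given range space.

The answer varies.
It is $O(1)$ for disks~\cite{MSW} and $O(\log\log(1/\eps))$ for axis-parallel rectangles~\cite{AES}.
There are general upper bounds in terms of union complexity and shallow-cell complexity~\cite{CGKS,CV,Var}, as well as further sufficient conditions for small nets, see~\cite{KS}.
The shallow-cell bound is attained by some range spaces~\cite{KMP}, but not by all: for rectangles, it gives nothing beyond the theorem of Haussler and Welzl.

Lower bounds have mostly been found one example at a time.
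Pach and Tardos~\cite{PT} proved that $\rho(\eps) = \Omega(\log\log(1/\eps))$ for rectangles and, by a different argument, that $\rho(\eps) = \Omega(\log(1/\eps))$ for the dual range space.
For lines in the plane, the results of~\cite{Alon,BSam,BSol} were recently improved to the optimal $\Omega(\log(1/\eps))$ by Hoshen and Samotij~\cite{HS}.
Their theorem covers almost-regular uniform hypergraphs of large degree in which two edges share at most one vertex.
To our knowledge, none of these methods yields matching bounds for all range spaces.
We show that one quantity does.

A \emph{weighting} is a finitely supported function $\mu \colon X \to [0,\infty)$.
We write $\mu(A) \coloneqq \sum_{v \in A} \mu(v)$ and call an edge $A$ \emph{heavy} if $\mu(A) \ge 1$.
Given a finitely supported probability distribution $\lambda$ on the heavy edges and a real $k \ge 0$, define the \emph{energy}
\begin{equation}
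  \label{eq:energy}
  E_k(\mu,\lambda) \coloneqq \mu(X) \cdot \Ex\Bigl[\mu(\bA \cap \bB) \cdot e^{k \mu(\bA \cap \bB)}\Bigr],
\end{equation}
where $\bA$ and $\bB$ are independent samples from $\lambda$.
The Cauchy--Schwarz inequality gives $E_0 \ge 1$.
Informally, $E_k$ is bounded when the random edge covers the weight evenly and two random edges through a common point share weight $O(1/k)$, with an exponential tail.
The \emph{capacity} of $\cH$ at scale $\eps$ is
\[
  \kappa(\eps) \coloneqq \sup\bigl\{k : E_k(\mu,\lambda) \le 2 \text{ for some $\mu$ and $\lambda$ with } \mu(X) \le 1/\eps\bigr\}.
\]
A unit weight on one vertex shows that $\kappa(\eps) \ge \log 2$.\footnote{Logarithms are natural unless a base is shown. Upper bounds $d$ on the VC-dimension are always at least one.}
Our main result is the following.

\begin{theorem}
  \label{thm:main}
  There is an absolute constant $C$ such that every range space of VC-dimension at most $d$ satisfies, for all $\eps \le 1/C$,
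  \[
    \kappa(C\eps)/C \le \rho(\eps) \le Cd \cdot \kappa(\eps).
  \]
  Moreover, for every $K \ge 1$ there is a $\gamma \in (0,1)$ such that, in every range space,
  \begin{equation}
    \label{eq:lower}
    E_k(\mu,\lambda) \le K \text{ and } \mu(X) = W
    \quad\Longrightarrow\quad
    f(\gamma/W) \ge \gamma k W.
  \end{equation}
\end{theorem}

Thus, when the VC-dimension is bounded, every true lower bound on $\rho$ can be proved, up to constants, by estimating intersections of pairs of edges.
For instance, the logarithmic lower bounds of~\cite{HS} and~\cite{PT} each reduce to a calculation of a few lines.

The proof also shows that the net sizes of a range space and of its dual cannot be far apart.
The \emph{dual} of $\cH$ has vertex set $\cH$ and an edge $\{A \in \cH : v \in A\}$ for each $v \in X$.
Let $\rho^*$ denote the function $\rho$ of the dual.

\begin{corollary}
  \label{cor:duality}
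  There is an absolute constant $C$ such that every range space of VC-dimension at most $d$ satisfies $\rho(\eps) \le Cd \cdot \exp\bigl(C\rho^*(\eps/C)\bigr)$ for all $\eps \in (0,1]$.
\end{corollary}

In particular, the $\log\log$ bound of Pach and Tardos is a formal consequence of their $\log$ bound.
The upper bound for rectangles in~\cite{AES} shows that the exponential is necessary.

Our arguments work equally well when the vertices have costs.
Suppose that $\cH$ is a nonempty family of nonempty subsets of a finite set $V$ and that $c \colon V \to (0,\infty)$.
The \emph{cost} of a weighting $\mu$ is $\sum_v c(v)\mu(v)$.
Let $\tau(\cH)$ be the least cost $c(S)$ of a set $S$ meeting all edges, and let $\tau^*(\cH)$ be the least cost of a weighting that makes all edges heavy.
The \emph{hereditary integrality gap} $g(\cH,c)$ is the maximum of $\tau(\cG)/\tau^*(\cG)$ over all $P \subseteq V$ and all nonempty $\cG \subseteq \cH(P) \setminus \{\emptyset\}$, with the same costs.
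For a weighting of cost $W$, we extend~\eqref{eq:energy}, which is the case $c \equiv 1$, by
\begin{equation}
  \label{eq:energy-costs}
  E_k(\mu,\lambda) \coloneqq W \sum_{v \in V} \frac{\mu(v)}{c(v)} \sum_{A,B \ni v} \lambda(A)\lambda(B) e^{k\mu(A \cap B)}.
\end{equation}
Let $\kappa(\cH,c)$ be the supremum of all $k$ for which this energy can be at most $2$.

\begin{theorem}
  \label{thm:costs}
  There is an absolute constant $C$ with the following properties.
  \begin{enumerate}
  \item[(a)] A randomised polynomial-time algorithm, given any $\cH$ and $c$, finds a set that meets all edges and has expected cost at most $C \cdot g(\cH,c) \cdot \tau^*(\cH)$.
  \item[(b)] If $\cH$ has VC-dimension at most $d$, then $\kappa(\cH,c)/C \le g(\cH,c) \le Cd \cdot \kappa(\cH,c)$.
  \end{enumerate}
\end{theorem}

The algorithm solves the linear programme, samples from the solution, discards the edges that were hit, and repeats.
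Earlier general algorithms either require a subroutine that finds small nets~\cite{BG,ERS} or are analysed through the VC-dimension and the shallow-cell complexity~\cite{AS,CGKS,Mus,Var}.
Part~(a) needs no such assumption.
It makes every bound on the integrality gap of a hereditary class constructive, however that bound was proved.
In this sense it is an analogue, for covering problems, of Bansal's theorem on hereditary discrepancy~\cite{Ban}.

\subsection*{Organisation}

Section~\ref{sec:tools} records two classical facts.
Both theorems are proved in Section~\ref{sec:proof}.
In Section~\ref{sec:examples}, we compute two examples, prove Corollary~\ref{cor:duality}, and discuss the limits of the formula.

\subsection*{Sources of the ideas}

Lemma~\ref{lemma:expensive} develops the key observation of Hoshen and Samotij~\cite{HS}: a small subset $S$ of a random set is missed by every edge that misses the whole set, while the rest of the random set behaves typically on the edges that miss $S$.
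The first step in the proof of Lemma~\ref{lemma:overlap} is the double sampling argument of~\cite{HW,VC}.
Solving a linear programme afresh after each round of sampling is a known device, see~\cite{BGRS}.
The use of a capacity is modelled on Lyons's theorem about percolation on trees~\cite{Lyons}.
The closest earlier result to Theorem~\ref{thm:costs} is due to P\'alv\"olgyi~\cite{Pal}: if the edges of size at least $h$ can be properly $2$-coloured in every trace, then the weighted integrality gap is at most $5000h$.
We have not compared that proof with ours, and it may overlap with Lemmas~\ref{lemma:rounding} and~\ref{lemma:expensive}.

\subsection*{Statement on the use of AI}

This note was written by an AI system.

\section{Standard tools}
\label{sec:tools}

Let $\cF$ be a family of nonempty subsets of a finite set $V$ with costs $c$.
For a nonnegative vector $y = (y_A)_{A \in \cF}$, write $|y| \coloneqq \sum_A y_A$ and $y(v) \coloneqq \sum_{A \ni v} y_A$.
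We call $y$ a \emph{packing} if $y(v) \le c(v)$ for all $v \in V$.
The first fact is linear programming duality.

\begin{lemma}
  \label{lemma:LP}
  The maximum of $|y|$ over all packings of $\cF$ equals $\tau^*(\cF)$.
\end{lemma}

The second is the lemma of Sauer~\cite{Sauer} and Shelah~\cite{Shelah}.

\begin{lemma}
  \label{lemma:sauer}
  If $\cH$ has VC-dimension at most $d$, then, for every finite set $Q$ and all $z \in (0,1]$,
  \[
    |\cH(Q)| \le \sum_{i \le d} \binom{|Q|}{i} \le z^{-d}(1+z)^{|Q|}.
  \]
\end{lemma}

\section{Proof of the main theorems}
\label{sec:proof}

In all lemmas of this section, $\cH$ is a hypergraph on a finite set $V$ with costs $c$.
For $S \subseteq V$, let $\cH - S$ be the family of edges that are disjoint from $S$.
Given a weighting $\mu$ and $k > 0$, the \emph{sample from $\mu$ at rate $k$} is the random set $\bR$ that contains each vertex $v$ independently with probability
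\[
  p(v) \coloneqq \min\{1, k\mu(v)\}.
\]
Note that $p(v) = k\mu(v)$ whenever $v \notin \bR$.

Let $\nu(S)$ be the value of $\tau^*$ on the family of heavy edges of $\cH - S$.
If $\mu$ has cost $W$, then $\nu(S) \le W$.
We call $\mu$ \emph{$k$-resilient} if $W > 0$ and the sample at rate $k$ satisfies $\Ex[\nu(\bR)] \ge 7W/8$.
Our first lemma says that resilient weightings are the only obstacle to rounding.

\begin{lemma}
  \label{lemma:rounding}
  A randomised polynomial-time algorithm, given $k > 0$ and a family $\cF \subseteq \cH$ of nonempty edges, finds a set meeting all edges of $\cF$.
  If no weighting of cost at most $\tau^*(\cF)$ is $k$-resilient, then the expected cost of this set is at most $(8k+1)\tau^*(\cF)$.
\end{lemma}

The second lemma turns resilience into small energy.
It is the only one of the four that involves the VC-dimension.

\begin{lemma}
  \label{lemma:small-energy}
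  Suppose that $\cH$ has VC-dimension at most $d$ and that $\mu$ is a $k$-resilient weighting of cost $W$.
  Let $t \coloneqq k/(1200d)$.
  Then there is a packing $y$ of the heavy edges with $|y| \ge 7W/8$ and
  \begin{equation}
    \label{eq:local-energy}
    \sum_{A,B \ni v} y_A y_B e^{t\mu(A \cap B)} \le \frac{3}{2} c(v)^2
    \qquad \text{for all } v \in V.
  \end{equation}
  In particular, $E_t(\mu, y/|y|) \le (3/2) \cdot (8/7)^2 < 2$.
\end{lemma}

For the converse, we need a softer version of $\nu$ that tolerates overloaded vertices.
Write $\bar{y}(v) \coloneqq \min\{c(v), y(v)\}$ and define
\[
  \sigma_\mu(S) \coloneqq \max_y \Bigl\{ \sum_{v \in V} \mu(v)\bar{y}(v) - \frac{|y|}{2} \Bigr\},
\]
where $y$ ranges over all nonnegative vectors supported on $\cH - S$.
The maximum exists because the first term is bounded and continuous.
A packing of heavy edges satisfies $\sum_v \mu(v)\bar{y}(v) = \sum_A y_A\mu(A) \ge |y|$, so Lemma~\ref{lemma:LP} gives
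\begin{equation}
  \label{eq:sigma-nu}
  \sigma_\mu(S) \ge \nu(S)/2.
\end{equation}

\begin{lemma}
  \label{lemma:survival}
  Suppose that $\mu$ has cost $W$ and that $E_k(\mu,\lambda) \le K$, where $k > 0$ and $K \ge 1$.
  Let $a \coloneqq \log(16K)$.
  Then there is a weighting $\mu' \le \mu$ whose sample $\bR$ at rate $k/(2a)$ satisfies $\Ex[\sigma_{\mu'}(\bR)] \ge W/(16K)$.
\end{lemma}

The last lemma says that, if $\sigma_\mu(\bR)$ is large, then $\bR$ itself has no cheap net.
Let $T_k(R)$ be the least cost of a subset of $R$ that meets every edge $A$ with $|A \cap R| \ge k/4$.
For $\beta \in (0,1]$, put
\[
  \alpha(\beta) \coloneqq \frac{\beta}{16\log(16/\beta)}.
\]

\begin{lemma}
  \label{lemma:expensive}
  Let $\bR$ be the sample at rate $k$ from a weighting $\mu$ of cost at most $W$.
  If $\Ex[\sigma_\mu(\bR)] \ge \beta W$, where $\beta \in (0,1]$, then $\Ex[T_k(\bR)] \ge \alpha(\beta) \cdot kW$.
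\end{lemma}

We deduce the two theorems before proving the lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  All costs in this proof equal one.
  For the upper bound, we may assume that $\kappa(\eps)$ is finite.
  Let $k \coloneqq 2400d \cdot \kappa(\eps)$, fix a finite set $P$ and $\eta \in [\eps,1]$, and let $\cF$ consist of the members of $\cH(P)$ with at least $\eta|P|$ elements.
  A constant weighting shows that $\tau^*(\cF) \le 1/\eta \le 1/\eps$.
  If some weighting of $P$ of total weight at most $1/\eps$ were $k$-resilient, then Lemma~\ref{lemma:small-energy} would give $\kappa(\eps) \ge 2\kappa(\eps)$, which is impossible.
  By Lemma~\ref{lemma:rounding}, $\cH(P)$ therefore has an $\eta$-net of size at most $(8k+1)/\eta$.
  Hence $\rho(\eps) \le 8k+1 = O(d \cdot \kappa(\eps))$.

  We next prove~\eqref{eq:lower}.
  Set
  \[
    a \coloneqq \log(16K), \quad
    \alpha \coloneqq \alpha\Bigl(\frac{1}{16K}\Bigr), \quad
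    \gamma \coloneqq \frac{\alpha}{16a}, \quad
    k' \coloneqq \frac{k}{2a}, \quad
    n \coloneqq k'W.
  \]
  If $n < 1$, then $\gamma kW < 1 \le f(\gamma/W)$, so assume that $n \ge 1$.
  Lemmas~\ref{lemma:survival} and~\ref{lemma:expensive}, applied to the trace on the support of $\mu$, supply a sample $\bR$ with $\Ex|\bR| \le n$ and $\Ex[T_{k'}(\bR)] \ge \alpha n$.
  Since $T_{k'}(\bR) \le |\bR|$ and $\Ex[|\bR|^2] \le n^2 + n \le 2n^2$, the outcomes with $|\bR| > 4n/\alpha$ contribute at most $\alpha n/2$ to $\Ex[T_{k'}(\bR)]$.
  Some outcome $P$ thus satisfies
  \[
    |P| \le 4n/\alpha
    \qquad\text{and}\qquad
    T_{k'}(P) \ge \alpha n/2 \ge \gamma kW.
  \]
  As $(\gamma/W) \cdot |P| \le k'/4$, every $(\gamma/W)$-net for $\cH(P)$ has at least $T_{k'}(P)$ elements.
  This proves~\eqref{eq:lower}.
  Taking $K = 2$, we obtain $\rho(\gamma\eps) \ge \gamma^2\kappa(\eps)$ for all $\eps \in (0,1]$, which gives the lower bound on $\rho$.
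\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:costs}]
  Write $g \coloneqq g(\cH,c)$.
  The weighting equal to $4/k$ on $R$ shows that $T_k(R) \le 4g \cdot c(R)/k$.
  Therefore, whenever the assumptions of Lemma~\ref{lemma:expensive} hold with $W > 0$, we have $\Ex[T_k(\bR)] \le 4gW$ and
  \begin{equation}
    \label{eq:rate}
    k \le 4g/\alpha(\beta).
  \end{equation}

  By~\eqref{eq:sigma-nu}, a $k$-resilient weighting satisfies these assumptions with $\beta = 7/16$.
  Since $4/\alpha(7/16) < 600$, no weighting is $k$-resilient when $k \ge 600g$.
  Moreover, $1 \le g \le |V|$, as every heavy edge has a vertex of weight at least $1/|V|$.
  Run the algorithm of Lemma~\ref{lemma:rounding} with $k = 600 \cdot 2^j$ for each $0 \le j \le \lceil \log_2|V| \rceil$ and return the cheapest result.
  One of these rates lies in $[600g, 1200g]$, so the expected cost is at most $10^4 g \cdot \tau^*(\cH)$.
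  This proves~(a).

  If $E_k(\mu,\lambda) \le 2$, then Lemma~\ref{lemma:survival} and~\eqref{eq:rate} give $k/(2\log 32) \le 4g/\alpha(1/32)$, which is the lower bound in~(b).
  For the upper bound, let $k \coloneqq 2400d \cdot \kappa(\cH,c)$.
  By Lemma~\ref{lemma:small-energy}, no trace of $\cH$ has a $k$-resilient weighting.
  Applying Lemma~\ref{lemma:rounding} in each trace yields $g \le 8k+1$.
\end{proof}

We turn to the four lemmas.

\begin{proof}[Proof of Lemma~\ref{lemma:rounding}]
  Let $J \coloneqq \lceil 8\log|V| \rceil$ and $\cF_0 \coloneqq \cF$.
  Given $\cF_j$, compute a weighting $\mu_j$ of cost $W_j \coloneqq \tau^*(\cF_j)$ that makes all its edges heavy.
  If $j < J$, draw a sample $\bR_j$ from $\mu_j$ at rate $k$ and set $\cF_{j+1} \coloneqq \cF_j - \bR_j$.
  The output is
  \[
    \bR_0 \cup \dotsb \cup \bR_{J-1} \cup \{v : \mu_J(v) \ge 1/|V|\},
  \]
  which meets every edge of $\cF$.
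  We have $W_j \le W_0$ and $W_{j+1} \le \nu(\bR_j)$, where $\nu$ is defined using $\mu_j$.
  Under the assumption of the lemma, no $\mu_j$ is $k$-resilient, and so $\Ex[W_j] \le (7/8)^j W_0$.
  The expected cost of the output is then at most
  \[
    k\sum_{j<J} \Ex[W_j] + |V| \cdot \Ex[W_J] \le (8k+1)W_0. \qedhere
  \]
\end{proof}

Lemma~\ref{lemma:small-energy} rests on the following fact: two edges that avoid two independent samples can hardly overlap.
The bound does not depend on the size of the edges or on how they are chosen.

\begin{lemma}
  \label{lemma:overlap}
  Suppose that $\cH$ has VC-dimension at most $d$ and that $\bR$ contains each vertex $v$ independently with probability $p(v)$.
  Let $\bA$ be a random edge, coupled with $\bR$ so that $\bA \cap \bR = \emptyset$, and let $\bB$ be an independent copy of $\bA$.
  Then
  \[
    \Ex\left[\exp\left(\frac{p(\bA \cap \bB)}{600d}\right)\right] \le \frac{3}{2}.
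  \]
\end{lemma}

\begin{proof}
  We first claim that, for every fixed $U \subseteq V$ and $z \in (0,1]$,
  \begin{equation}
    \label{eq:double-sampling}
    \Ex\bigl[2^{p(\bA \cap U)}\bigr] \le z^{-d} e^{2z \cdot p(U)}.
  \end{equation}
  Let $\bR'$ be a copy of $\bR$ that is independent of $(\bR,\bA)$, and let $Q \coloneqq U \cap (\bR \mathbin{\triangle} \bR')$.
  Since $\bA$ avoids $\bR$, the set $\bA \cap U \cap \bR' = \bA \cap Q$ belongs to $\cH(Q)$ and is contained in $\bR'$.
  Using $2^x \le 1+x$ for $x \in [0,1]$, we get
  \[
    \Ex\bigl[2^{p(\bA \cap U)}\bigr]
    \le \Ex\bigl[2^{|\bA \cap U \cap \bR'|}\bigr]
    \le \Ex\Bigl[\sum_{F \in \cH(Q)} 2^{|F|} \1_{F \subseteq \bR'}\Bigr]
    = \Ex|\cH(Q)|.
  \]
  The equality holds because, given $Q$, its elements lie in $\bR'$ independently with probability $1/2$.
  Each $v \in U$ belongs to $Q$ independently with probability at most $2p(v)$, so Lemma~\ref{lemma:sauer} yields~\eqref{eq:double-sampling}.

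  We apply this to the level sets of the function $\pi(v) \coloneqq \Pr(v \in \bA)$.
  For $j \ge 1$, define
  \[
    U_j \coloneqq \{v : \pi(v) > 2^{-j}\}, \qquad
    M_j \coloneqq p(\bA \cap U_j), \qquad
    m_j \coloneqq \log_2 \Ex[2^{M_j}].
  \]
  The definition of $U_j$ and Jensen's inequality give $2^{-j}p(U_j) \le \Ex[M_j] \le m_j$.
  Hence~\eqref{eq:double-sampling} with $z = 2^{-j-3}$ bounds the finite number $m_j$ in terms of itself:
  \[
    m_j \le d(j+3) + \frac{\log_2 e}{4} \cdot m_j \le d(j+3) + \frac{m_j}{2}.
  \]
  It follows that $m_j \le 8dj$, and so $\Pr(M_j \ge 9dj) \le 2^{-j}$ by Markov's inequality.
  Outside $U_j$, we use the independence of $\bA$ and $\bB$.
  Since $\pi \le 2^{1-i}$ on $U_i \setminus U_{i-1}$,
  \[
    \Ex\bigl[p\bigl((\bA \cap \bB) \setminus U_j\bigr)\bigr]
    = \sum_{v \notin U_j} p(v)\pi(v)^2
    \le \sum_{i>j} 2^{1-i}\Ex[M_i]
    \le 16d(j+2)2^{-j}
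    \le 48dj \cdot 2^{-j}.
  \]
  By Markov's inequality again, $Y \coloneqq p(\bA \cap \bB)/(60d)$ satisfies $\Pr(Y \ge j) \le 2^{1-j}$ for all $j \ge 1$.
  Thus $\lfloor Y \rfloor$ is stochastically dominated by a variable that takes each value $j \ge 1$ with probability $2^{-j}$, and
  \[
    \Ex[e^{Y/10}] \le \sum_{j \ge 1} 2^{-j} e^{(j+1)/10} = \frac{e^{1/5}}{2 - e^{1/10}} < \frac{3}{2}. \qedhere
  \]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:small-energy}]
  Let $\bR$ be the sample from $\mu$ at rate $k$.
  For each $R \subseteq V$, Lemma~\ref{lemma:LP} gives a packing $y^R$ of the heavy edges of $\cH - R$ with $|y^R| = \nu(R)$.
  Then $y \coloneqq \Ex[y^{\bR}]$ is a packing with $|y| \ge 7W/8$.

  Fix $v \in V$.
  Given $\bR$, let $\bA$ equal each edge $A \ni v$ with probability $y^{\bR}_A/c(v)$, and let $\bA \coloneqq \emptyset$ with the remaining probability.
  Then $\bA$ avoids $\bR$, so $p = k\mu$ on $\bA$.
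  Moreover, $\Pr(\bA = A) = y_A/c(v)$ for all $A \ni v$.
  The hypergraph $\cH \cup \{\emptyset\}$ has VC-dimension at most $d+1 \le 2d$, and Lemma~\ref{lemma:overlap} applied to it gives~\eqref{eq:local-energy}.
  Substituting into~\eqref{eq:energy-costs}, we obtain $E_t(\mu, y/|y|) \le (3/2) \cdot W^2/|y|^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:survival}]
  We first remove the vertices of large weight.
  Let $Z \coloneqq \{v : k\mu(v) > a\}$ and $\ell(v) \coloneqq \sum_{A \ni v}\lambda(A)$.
  By~\eqref{eq:energy-costs} and the Cauchy--Schwarz inequality,
  \[
    K \ge e^a W \sum_{v \in Z} \frac{\mu(v)\ell(v)^2}{c(v)} \ge 16K\Bigl(\sum_{v \in Z}\mu(v)\ell(v)\Bigr)^2.
  \]
  Let $\mu'$ agree with $\mu$ outside $Z$ and vanish on $Z$.
  As $\lambda$ is supported on heavy edges, $\sum_v \mu(v)\ell(v) \ge 1$, and hence $\sum_v \mu'(v)\ell(v) \ge 3/4$.

  Let $\bR$ be the sample from $\mu'$ at rate $k/(2a)$.
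  All its probabilities $p(v)$ are at most $1/2$, so for every set $A$,
  \[
    q(A) \coloneqq \Pr(A \cap \bR = \emptyset) \ge e^{-2p(A)} \ge e^{-k\mu(A)}.
  \]
  Put $s \coloneqq W/(2K)$ and $y_A \coloneqq s\lambda(A)\1_{A \cap \bR = \emptyset}/q(A)$.
  This vector is supported on $\cH - \bR$, and
  \[
    \Ex[y_A] = s\lambda(A), \qquad
    \Ex[y_Ay_B] = \frac{s^2\lambda(A)\lambda(B)}{q(A \cap B)} \le s^2\lambda(A)\lambda(B)e^{k\mu(A \cap B)}.
  \]
  Since $\bar{y}(v) \ge y(v) - y(v)^2/(4c(v))$, we conclude that
  \[
    \Ex[\sigma_{\mu'}(\bR)] \ge \frac{3s}{4} - \frac{s^2K}{4W} - \frac{s}{2} = \frac{W}{16K}. \qedhere
  \]
\end{proof}

With equal costs, Lemma~\ref{lemma:expensive} would follow from a union bound over all small nets, as in~\cite{HS}.
With general costs this bound fails, because a cheap net may contain a great many cheap vertices.
We therefore treat one scale of costs at a time.
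At each scale, we replace the cheaper part of the net by the whole cheaper part of the sample, which does not have to be enumerated.

\begin{proof}[Proof of Lemma~\ref{lemma:expensive}]
  The statement is invariant under scaling $c$ and $W$, so we may assume that all costs lie in $(1,2^L]$ for some integer $L$.
  Let $V_i \coloneqq \{v : 2^{i-1} < c(v) \le 2^i\}$.
  For a set $U$, write $U_{<i} \coloneqq U \cap \bigcup_{j<i}V_j$ and $U_{\ge i} \coloneqq U \setminus U_{<i}$.
  Let $\bS \subseteq \bR$ be a set attaining $T_k(\bR)$.
  For $1 \le i \le L+1$, define
  \[
    F_i(y) \coloneqq \sum_{v \in \bR_{\ge i}}\bar{y}(v) + \frac{1}{2}\sum_{v \in V_{<i}}p(v)\bar{y}(v) - \frac{k}{4}|y|,
  \]
  and let $\Psi_i$ be the maximum of $F_i$ over all nonnegative $y$ supported on $\cH - (\bR_{<i} \cup \bS_{\ge i})$.
  Every edge that misses $\bS$ has fewer than $k/4$ vertices in $\bR$, and $p = k\mu$ outside $\bR$.
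  These two facts give, respectively,
  \begin{equation}
    \label{eq:endpoints}
    \Psi_1 = 0
    \qquad\text{and}\qquad
    \Psi_{L+1} = \frac{k}{2} \cdot \sigma_\mu(\bR).
  \end{equation}

  Fix $1 \le i \le L$.
  For each deterministic $S \subseteq V_{\ge i}$, let $y^S$ maximise $F_{i+1}$ among the nonnegative vectors supported on $\cH - (\bR_{<i} \cup S)$.
  This problem depends only on $S$ and $\bR \setminus V_i$, so we may choose $y^S$ as a function of these two sets.
  On $V_i$, the function $\varphi \coloneqq 2^{-i}\bar{y}^S$ takes values in $[0,1]$, and it vanishes on $S$.
  Define
  \[
    Z_i(S) \coloneqq 2^{-i}\bigl(F_{i+1}(y^S) - F_i(y^S)\bigr) = \sum_{v \in V_i}\Bigl(\frac{p(v)}{2} - \1_{v \in \bR}\Bigr)\varphi(v).
  \]
  Since $\bS \subseteq \bR$, we have $\bR_{<i} \cup \bS_{\ge i} \subseteq \bR_{<i+1} \cup \bS_{\ge i+1}$.
  Taking $S = \bS_{\ge i}$, we thus find that
  \begin{equation}
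    \label{eq:step}
    \Psi_{i+1} \le F_{i+1}\bigl(y^{\bS_{\ge i}}\bigr) \le \Psi_i + 2^iZ_i(\bS_{\ge i}).
  \end{equation}

  To estimate the last term, fix $S$ again and condition on $\bR \setminus V_i$ and on the event $S \subseteq \bR$.
  Then $\varphi$ is determined, while the vertices of $V_i \setminus S$ still belong to $\bR$ independently with their original probabilities.
  As $1 - e^{-x} \ge x/2$ on $[0,1]$, the conditional expectation of $e^{Z_i(S)}$ equals
  \[
    \prod_{v \in V_i \setminus S} e^{p(v)\varphi(v)/2}\Bigl(1 - p(v)\bigl(1 - e^{-\varphi(v)}\bigr)\Bigr) \le 1.
  \]
  Setting $z \coloneqq \beta/16$ and summing over $S$, we obtain
  \[
    \Ex\Bigl[\sum_{S \subseteq \bR_{\ge i}} z^{|S|}e^{Z_i(S)}\Bigr]
    \le \prod_{v \in V_{\ge i}}\bigl(1 + zp(v)\bigr)
    \le e^{z \cdot p(V_{\ge i})}.
  \]
  Keeping only the term $S = \bS_{\ge i}$ and applying Jensen's inequality gives
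  \[
    \Ex[Z_i(\bS_{\ge i})] \le \log(1/z) \cdot \Ex|\bS_{\ge i}| + z \cdot p(V_{\ge i}).
  \]

  Finally, multiply this by $2^i$ and sum over $i$.
  A vertex $v \in V_j$ is counted with total coefficient $\sum_{i \le j}2^i < 4c(v)$.
  By~\eqref{eq:endpoints} and~\eqref{eq:step},
  \[
    \frac{\beta kW}{2} \le \frac{k}{2}\Ex[\sigma_\mu(\bR)] \le 4\log(1/z) \cdot \Ex[c(\bS)] + 4zkW.
  \]
  Since $4z = \beta/4$, this rearranges to $\Ex[c(\bS)] \ge \alpha(\beta) \cdot kW$.
\end{proof}

\section{Lines, rectangles, and duality}
\label{sec:examples}

\subsection*{Lines}

Let $\cG$ be an $r$-uniform hypergraph on $N$ vertices with average degree $D \ge 1$ and maximum degree at most $KD$, in which distinct edges share at most $s$ vertices.
Take $\mu \equiv 1/r$ and let $\lambda$ be uniform, so that $W = N/r$ and $|\cG| = DW$.
The degree bound gives $E_0 \le K$.
Treating the event $\bA = \bB$ separately, we get
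\[
  E_k(\mu,\lambda) \le e^k/D + Ke^{ks/r}.
\]
Hence~\eqref{eq:lower} applies with $k = \min\{r/s, \log D\}$.
In contrast with~\cite[Theorem~1.2]{HS}, the degree need not be large in terms of $N$.

Now let the vertices be the points of $\{1,\dotsc,m\} \times \{1,\dotsc,2m^2\}$, and let the edges be the lines $y = ax+b$ with integers $1 \le a \le m$ and $1 \le b \le m^2$.
Then $r = m$, $s = 1$, $D = m/2$, $K = 2$, and $W = 2m^2$.
We recover the theorem of Hoshen and Samotij that $f(\eps) = \Omega(1/\eps \cdot \log(1/\eps))$ for lines in the plane.

\subsection*{Rectangles}

Consider the dual of the range space of axis-parallel rectangles.
For $0 \le i \le L$, tile the unit square with the $2^L$ dyadic rectangles of \emph{shape} $i$, which have width $2^{-i}$ and height $2^{i-L}$.
Give each of these rectangles weight $1/(L+1)$, so that $W = 2^L$.
Let $\lambda$ choose the edge defined by the centre of a uniformly random dyadic square of side $2^{-L}$.

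Two such points share a rectangle of shape $i$ exactly when their abscissae agree in the first $i$ binary digits and their ordinates agree in the first $L-i$.
This has probability $2^{-L}$.
Given this event, they share one of shape $i+j$ (respectively, $i-j$) only if their abscissae (respectively, ordinates) agree in $j$ further digits.
The number of shared rectangles is thus dominated by $1+G+G'$, where $G$ and $G'$ are independent and take each value $j \ge 0$ with probability $2^{-j-1}$.
For $k \coloneqq (L+1)\log(3/2)$, averaging over $i$ gives
\[
  E_k(\mu,\lambda) \le \Ex\bigl[(3/2)^{1+G+G'}\bigr] = 6.
\]
Now~\eqref{eq:lower} yields the bound $f(\eps) = \Omega(1/\eps \cdot \log(1/\eps))$ of Pach and Tardos.

\subsection*{Duality}

The idea is to exchange the roles of the weighting and the packing in Lemma~\ref{lemma:small-energy}.

\begin{proof}[Proof of Corollary~\ref{cor:duality}]
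  By~\cite{HW}, $\rho(\eps)$ is finite.
  Let $k \coloneqq (\rho(\eps)-2)/8$ and $t \coloneqq k/(1200d)$.
  We may assume that $t > 1$, as otherwise $\rho(\eps) = O(d)$.
  Since $8k+1 < \rho(\eps)$, Lemma~\ref{lemma:rounding} implies that some trace, with unit costs, has a $k$-resilient weighting $\mu$ of total weight $W \le 1/\eps$.
  Let $y$ be the packing from Lemma~\ref{lemma:small-energy}.
  We regard it as a vector on $\cH$ by choosing one edge of $\cH$ for each member of the trace.

  We have $\sum_A y_A\mu(A) = \sum_v \mu(v)y(v) \le W$, and so $\sum_A y_A(\mu(A)-1) \le W/8$.
  Setting $y_A$ to zero whenever $\mu(A) > 2$ therefore leaves $3W/4 \le |y| \le W$.
  Let $U \coloneqq \{v : y(v) \ge 1/2\}$.
  Since $3W/4 \le \sum_v \mu(v)y(v) \le (W+\mu(U))/2$, we have $\mu(U) \ge W/2$.

  In the dual range space, take the weighting $\mu^* \coloneqq 2y$.
  The edges defined by the points of $U$ are heavy, and we let $\lambda^*$ choose among them in proportion to $\mu$.
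  Write $y(u,v) \coloneqq \sum_{A \ni u,v}y_A$, which is at most one on the support of $\mu$.
  Let $s \coloneqq (\log t)/2$, so that $e^{2sx} \le 1+tx$ for $x \in [0,1]$.
  Then
  \[
    \begin{split}
      E_s(\mu^*,\lambda^*)
      &\le \frac{16}{W}\sum_{u,v}\mu(u)\mu(v)\bigl(y(u,v) + t \cdot y(u,v)^2\bigr) \\
      &= \frac{16}{W}\Bigl(\sum_A y_A\mu(A)^2 + \sum_v \mu(v)\sum_{A,B \ni v}y_Ay_B \cdot t\mu(A \cap B)\Bigr).
    \end{split}
  \]
  The first sum in the last line is at most $2W$, and the second is at most $3W/2$ by~\eqref{eq:local-energy}.
  Hence the energy is at most $56$.
  As $\mu^*$ has total weight at most $2/\eps$, implication~\eqref{eq:lower} with $K = 56$ gives $\rho^*(\gamma\eps/2) \ge (\gamma^2/2)\log t$.
  The corollary follows, because $\rho(\eps) = 9600dt+2$.
\end{proof}

\subsection*{Upper bounds and limitations}

The capacity can also be bounded from above directly.
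Suppose that, for every weighting of total weight $W \le 1/\eps$, the heavy edges fall into at most $\phi W$ classes such that any two edges in one class share weight at least $\theta \in (0,1]$.
Then $E_k \ge \theta e^{k\theta}/\phi$, and so $\kappa(\eps) \le \theta^{-1}\log(2\phi/\theta)$.
This is in line with the exponential relation between the sizes of nets and of Mnets that Mustafa and Ray~\cite{MR} observed in examples.

Some dependence on $d$ in Theorem~\ref{thm:main} is unavoidable.
The family of all subsets of a $d$-element set has $\rho(1/2) \ge d/4$.
On the other hand, for any $\mu$ and $\lambda$ on $d$ points, the Cauchy--Schwarz inequality shows that $Y \coloneqq \mu(\bA \cap \bB)$ satisfies $\Ex[Y] \ge 1/W$ and $\Ex[Y^2] \ge \max\{1/W^2, 1/d\}$.
Hence $E_k \ge 1+k/\sqrt{d}$ and $\kappa(\eps) \le \sqrt{d}$ for all $\eps$.
We do not know where between $\sqrt{d}$ and $d$ the optimal factor lies.
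Finally, our lower bounds use the fact that a net must be a subset of the point set, so they do not apply to weak $\eps$-nets.

\end{document}
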